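\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\dC}{d_{\mathcal C}}
\newcommand{\dTV}{d_{\mathrm{TV}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\diag}{diag}

\title{A Gram matrix Berry--Esseen theorem for convex sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

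\begin{document}
\maketitle

\begin{abstract}
Let $X_1,\ldots,X_n$ be independent centered random vectors in $\R^d$ with total covariance $I_d$. We prove that the distance over convex sets between their sum and $N(0,I_d)$ is at most $C_0\,\E\bigl(\sum_{i,j}|\ip{X_i}{X_j}|^3\bigr)^{1/2}$, where $C_0$ is universal. Up to the value of the constant, this contains the dimension-free third- and fourth-moment bounds of Ling and Zhilova. For i.i.d.\ isotropic vectors whose one-dimensional marginals have bounded sixth moments, it lowers the known rate $d/\sqrt n$ to $d^{3/4}/\sqrt n$. Wishart matrices show that the new rate is optimal. Under marginal moments of order $p\in[3,6)$, we determine the sample size needed for the central limit theorem up to a logarithmic factor.
\end{abstract}

\section{Introduction}

The error in the multivariate central limit theorem over convex sets is usually estimated through moments of the lengths of the summands. In high dimension, independent summands are often nearly orthogonal, and such estimates cannot detect this. We ask whether products of lengths can be replaced by inner products.

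Throughout, $X_1,\ldots,X_n$ are independent random vectors in $\R^d$ with finite third moments and
\begin{equation}\label{eq.norm}
\E X_i=0,\qquad \sum_{i=1}^n\Cov(X_i)=I_d.
\end{equation}
Write $S:=\sum_iX_i$, take $Z\sim N(0,I_d)$, and put
$$
\Delta_{n,d}:=\sup_{C\text{ convex Borel}}|\Prob(S\in C)-\Prob(Z\in C)|,
\qquad
\beta_p:=\sum_{i=1}^n\E\|X_i\|^p.
$$
For a finite family of vectors $x=(x_i)$, and for the array $X=(X_i)$, define
$$
\Lambda(x):=\Bigl(\sum_{i,j}|\ip{x_i}{x_j}|^3\Bigr)^{1/2},
\qquad
\mathcal L:=\E\Lambda(X).
$$
The sum includes the terms $i=j$. Replacing each $|\ip{X_i}{X_j}|$ by $\|X_i\|\|X_j\|$ turns $\mathcal L$ into $\beta_3$. Thus $\mathcal L\le\beta_3$, with equality when $d=1$.

\begin{theorem}[Gram matrix bound]\label{thm.main}
There is a universal constant $C_0\ge1$ such that, under \eqref{eq.norm},
$$
\Delta_{n,d}\le C_0\,\E\Bigl(\sum_{i,j=1}^n|\ip{X_i}{X_j}|^3\Bigr)^{1/2}.
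$$
\end{theorem}

The first consequence is that the known dimension-free bounds are special cases.

\begin{corollary}[Euclidean moments]\label{cor.radial}
If $3\le p\le4$ and $\beta_p\le1$, then $\mathcal L\le2\beta_p^{1/(p-2)}$. Hence $\Delta_{n,d}\le2C_0\beta_p^{1/(p-2)}$ for all $3\le p\le4$ and all values of $\beta_p$.
\end{corollary}

Now let $X_i=Y_i/\sqrt n$, where the $Y_i$ are i.i.d.\ and isotropic, that is, centered with covariance $I_d$. Set
$$
\kappa_p:=\sup_{\|\theta\|=1}\bigl(\E|\ip{Y_1}{\theta}|^p\bigr)^{1/p}.
$$

\begin{corollary}[Marginal moments]\label{cor.iid}
For i.i.d.\ isotropic vectors and $3\le p\le6$,
$$
\Delta_{n,d}
\le C_0\left[\frac{(\E|\ip{Y_1}{Y_2}|^3)^{1/2}}{\sqrt n}+\frac{(\E\|Y_1\|^p)^{3/p}}{n^{3/2-3/p}}\right]
\le C_0\kappa_p^3\left[\frac{d^{3/4}}{\sqrt n}+\Bigl(\frac{d}{n^{1-2/p}}\Bigr)^{3/2}\right].
$$
In particular, $\Delta_{n,d}\le2C_0\kappa_6^3\,d^{3/4}/\sqrt n$.
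\end{corollary}

When $\kappa_p$ is bounded, the central limit theorem over convex sets therefore holds as soon as $n\gg d^{\max\{3/2,\;p/(p-2)\}}$. For uniformly sub-Gaussian or sub-exponential marginals, the condition is $n\gg d^{3/2}$. The exponent is optimal for every $p\ge3$.

\begin{theorem}[Lower bounds]\label{thm.lower}
\textup{(i)} There is a universal $c>0$ with the following property. For every $d\ge3$, some isotropic law satisfies $\kappa_p\le p$ for all $p\ge3$ and
$$
\Delta_{n,d}\ge c\,d^{3/4}/\sqrt n\qquad\text{for all }n\ge3d^{3/2}.
$$
\textup{(ii)} If $3\le p<6$ and $1\le n\le\bigl(d/(64\log(d+1))\bigr)^{p/(p-2)}$, then some isotropic law satisfies $\kappa_p\le4$ and $\Delta_{n,d}\ge1/3$.
\end{theorem}

Part (ii) also shows that the diagonal terms in Theorem~\ref{thm.main} cannot be deleted. For the largest admissible $n$, the off-diagonal terms contribute $O(d^{3/4}/\sqrt n)$, which tends to zero as $d\to\infty$.

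\subsection{Background and related work}

G\"otze \cite{Gotze} bounded $\Delta_{n,d}$ by a multiple of $d\beta_3$. Bentkus \cite{Bentkus03,Bentkus05} reduced the factor $d$ to $d^{1/4}$, and Rai\v c \cite{Raic} obtained explicit constants for general independent sums. Ling \cite{Ling} removed the dimension factor and proved $\Delta_{n,d}\le980\beta_3$.

Fourth moments give a better dependence on the dimension. Fang and Koike \cite{FangKoike} obtained the order $d^{1/4}\beta_4^{1/2}$ up to a logarithm, which Cai, Yang and Zhang \cite{CYZ} removed. The strongest previous result we know is due to Zhilova \cite{ZhilovaConvex}:
$$
\Delta_{n,d}\le16.88\,\beta_4^{1/2},\qquad
\Delta_{n,d}\le49.7\,\beta_p^{1/(p-2)}\quad(3\le p<4).
$$
She also determined the worst-case error for i.i.d.\ sums under a constraint on $\E\|Y_1\|^p$. It is never of smaller order than $\min\{1,d/\sqrt n\}$, so no bound based on the lengths alone reaches the range $d^{3/2}\ll n\lesssim d^2$. For ellipsoids, she proved bounds that do depend on directions \cite{ZhilovaEll}; they give the rate $\sqrt{d/n}$ when $\kappa_4$ is bounded. Theorem~\ref{thm.lower}(i) shows that general convex sets behave differently. The quantity $\E|\ip{Y_1}{Y_2}|^3$ is an absolute version of Mardia's skewness \cite{Mardia}.

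Several parts of our argument have precedents. Proving a bound for Rademacher sums with the help of adapted Gaussian noise, and transferring it to general sums by swapping with independent copies, is the strategy of \cite{ZhilovaConvex}. Noise of different sizes on different subspaces, and integration by parts in independent blocks, are used in \cite{Ling}. Hilbert--Schmidt norms of moment tensors are central in the work of Bonis \cite{Bonis}. Controlling higher derivatives through the Fisher information of several convolution factors appears in \cite{BCG}. Our example for Theorem~\ref{thm.lower}(i) is suggested by the total variation threshold for Wishart matrices \cite{BDER,JiangLi}. The main new steps are the halving scheme in Section~\ref{sec.halving} and the contraction inequality in Section~\ref{sec.convex}.

We do not improve the numerical constants of \cite{Ling,ZhilovaConvex}; the constant $C_0$ produced by our proof is very large. For $3\le p<6$, a logarithmic gap remains between the sufficient and necessary sample sizes. The bound also takes no advantage of cancellation in the third moments.

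\subsection{Organization of the paper}

Section~\ref{sec.weights} introduces weights that encode the Gram matrix and survive linear contractions. Section~\ref{sec.conversion} estimates the total variation cost of turning random signs into Gaussian variables. In Section~\ref{sec.halving}, we iterate this estimate to show that a Rademacher sum is close to Gaussian after a small amount of noise is added. Section~\ref{sec.convex} removes the noise for convex sets. Theorem~\ref{thm.main} and its corollaries are proved in Section~\ref{sec.main}, and the lower bounds in Appendix~\ref{app.lower}.

\subsection{Notation}

The Euclidean, operator and Hilbert--Schmidt norms are $\|\cdot\|$, $\|\cdot\|_\op$ and $\|\cdot\|_\HS$, and $\preceq$ is the positive semidefinite order. We write $\dC$ and $\dTV$ for the largest difference of probabilities over convex Borel sets and over all Borel sets. Neither distance increases when the same independent vector is added to both arguments. The symbol $Z_B$ stands for a centered Gaussian vector with covariance $B$, the $\epsilon_i$ are uniform signs, and the $g_i$ are standard Gaussian variables. These are independent of each other and of everything else. For a family $(w_i)$ and a set of indices $D$, put $\Gamma_D:=\sum_{i\in D}w_iw_i^\top$. A test function is a smooth function that is bounded together with each of its derivatives. The letter $c$ denotes a universal constant, and $c_K$ a constant depending only on $K$; their values may vary.

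Entrywise products and powers of matrices are written $\mathsf a\circ\mathsf b$ and $\mathsf a^{\circ k}$. For positive semidefinite matrices, the Schur product theorem gives
\begin{equation}\label{eq.schur}
\mathsf a\preceq\mathsf a'\ \Longrightarrow\ 0\preceq\mathsf a\circ\mathsf b\preceq\mathsf a'\circ\mathsf b,
\qquad
\|\mathsf a\circ\mathsf b\|_\op\le\|\mathsf a\|_\op\max_i\mathsf b_{ii}.
\end{equation}
In particular, $\|\mathsf a^{\circ3}\|_\op$ and $\sum_{i,j}\mathsf a_{ij}^4$ are increasing functions of $\mathsf a\succeq0$.

\section{Gram weights and balanced blocks}\label{sec.weights}

The induction in Section~\ref{sec.main} requires linear changes of variables. We therefore retain only two properties of $\Lambda$, both stable under contractions. Nonnegative numbers $(q_i)$ are called \emph{weights} for a finite family $(w_i)$ if
\begin{equation}\label{eq.weights}
\bigl(\ip{w_i}{w_j}^3\bigr)_{i,j}\preceq\diag(q_i),
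\qquad
\|\Gamma_D\|_\HS^3\le|D|\sum_{i\in D}q_i\quad\text{for every }D.
\end{equation}

\begin{lemma}[Gram Weights]\label{lem.weights}
Every family $w$ has weights with sum $\Lambda(w)^2$. Weights for $(w_i)$ remain weights for subfamilies, and for $(a_iTw_i)$ whenever $0\le a_i\le1$ and $\|T\|_\op\le1$. They satisfy
\begin{equation}\label{eq.fourth}
\|w_i\|^6\le q_i,\qquad \sum_{i,j}\ip{w_i}{w_j}^4\le\sum_iq_i^{4/3}.
\end{equation}
\end{lemma}

\begin{proof}
Take $q_i:=\sum_j|\ip{w_i}{w_j}|^3$. The first condition in \eqref{eq.weights} holds by diagonal dominance. The second follows from H\"older's inequality:
$$
\|\Gamma_D\|_\HS^2=\sum_{i,j\in D}\ip{w_i}{w_j}^2\le|D|^{2/3}\Bigl(\sum_{i\in D}q_i\Bigr)^{2/3}.
$$
Let $\mathsf b$ be the Gram matrix of $w$. Applying $T$ decreases $\mathsf b$, and hence $\mathsf b^{\circ3}$, in the positive semidefinite order. The factors $a_i$ conjugate $\mathsf b^{\circ3}$ by $\diag(a_i^3)$. Neither operation increases $\|\Gamma_D\|_\HS$. Finally, the first condition in \eqref{eq.weights} gives $\|w_i\|^6\le q_i$ and
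$\sum_{i,j}\mathsf b_{ij}^4=\tr(\mathsf b^{\circ3}\mathsf b)\le\sum_iq_i\|w_i\|^2$.
\end{proof}

We use the following theorem of Marcus, Spielman and Srivastava \cite[Corollary~1.5]{MSS}. If $\sum_iu_iu_i^\top=I_d$ and $\|u_i\|^2\le\varepsilon$, then for every $r$ the indices can be divided into $r$ parts so that the sum over each part has operator norm at most $(r^{-1/2}+\varepsilon^{1/2})^2$.

\begin{lemma}[Balanced Blocks]\label{lem.blocks}
There is a universal $\varepsilon_0\in(0,1)$ with the following property. Suppose that $B\succeq0$, that $H:=B+\Gamma_D$ is invertible, and that $w_i^\top H^{-1}w_i\le\varepsilon_0$ for $i\in D$. For $r\in\{2,5\}$, there is a partition $D_1,\ldots,D_r$ of $D$ with $B+\Gamma_{D_a}\succeq H/(2r)$ for every $a$.
\end{lemma}

\begin{proof}
Write $H^{-1/2}BH^{-1/2}$ as a finite sum of matrices $uu^\top$ with $\|u\|^2\le\varepsilon_0$. Apply the theorem to these vectors together with the $H^{-1/2}w_i$. Since the parts sum to $I_d$, each has smallest eigenvalue at least $1-(r-1)(r^{-1/2}+\varepsilon_0^{1/2})^2$. This exceeds $1/(2r)$ for small $\varepsilon_0$. The added vectors in any one part contribute at most $H^{-1/2}BH^{-1/2}$.
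\end{proof}

\section{Scores and Gaussian conversion}\label{sec.conversion}

A square-integrable random vector $\rho$, defined on the same probability space as $V$, is called a \emph{score} for $V$ if $\E\nabla f(V)=\E[\rho f(V)]$ for all test functions $f$. For example, $B^{-1}Z_B$ is a score for $Z_B$, and its second-moment matrix is $B^{-1}$. Independent scores let us estimate a sum of derivatives in $L^2$, even when the derivatives are evaluated at different points.

\begin{lemma}[Shifted Derivatives]\label{lem.shift}
Let $B\succ0$. Suppose that $(W,(h_i))$, $Z_B$ and $(V_1,\rho_1),\ldots,(V_k,\rho_k)$ are independent, that $\rho_b$ is a score for $V_b$, and that $h_i^\top B^{-1}h_i\le K$. Put $V:=W+Z_B+V_1+\cdots+V_k$. For deterministic vectors $w_{b,i}$, there are random variables $R_i$ such that, for all test functions,
$$
\E D^kf(V+h_i)[w_{1,i},\ldots,w_{k,i}]=\E[R_if(V)].
$$
Moreover,
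$$
(\E R_iR_j)_{i,j}=\mathsf k\circ\mathsf m_1\circ\cdots\circ\mathsf m_k,
\qquad
(\mathsf m_b)_{ij}:=w_{b,i}^\top\E[\rho_b\rho_b^\top]w_{b,j},
$$
where $\mathsf k\succeq0$ and $|\mathsf k_{ij}|\le e^K$.
\end{lemma}

\begin{proof}
Conditionally on $(W,(h_i))$, shifting $Z_B$ by $h_i$ amounts to multiplying by the likelihood ratio
$L_i:=\exp(h_i^\top B^{-1}Z_B-\tfrac12h_i^\top B^{-1}h_i)$, and $\E L_i^2\le e^K$. Remove one derivative with each score. This gives $R_i=L_i\prod_b\ip{\rho_b}{w_{b,i}}$. The factors are independent, so the last assertion holds with $\mathsf k_{ij}:=\E L_iL_j$.
\end{proof}

Let $\xi:=\sqrt{1-t}\,\epsilon+\sqrt t\,g$, and let $U$ be an independent variable with density $\frac34(1-u^2)$ on $[-1,1]$. Put $\delta:=\sqrt{1-t}\,(U-\epsilon)$, so that $|\delta|\le2$. The trapezoid formula reads
$$
\tfrac12\bigl(\phi'(1)+\phi'(-1)\bigr)-\tfrac12\bigl(\phi(1)-\phi(-1)\bigr)=\tfrac13\E\phi'''(U).
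$$
Apply it to $\phi(u)=F(\sqrt{1-t}\,u+\sqrt t\,g)$, and to the same function with $F'$ in place of $F$. Gaussian integration by parts in $g$ then yields, for a test function $F$ on $\R$,
\begin{equation}\label{eq.scalar}
\E[F'(\xi)-\xi F(\xi)]=\frac{(1-t)^2}3\,\E F'''(\xi+\delta),
\qquad
\frac{d}{dt}\E F(\xi)=\frac{1-t}6\,\E F''''(\xi+\delta).
\end{equation}

The next two lemmas concern a matrix $B\succ0$, a family $(w_i)_{i\in F}$, and a number $\tau\in[0,1]$ such that
\begin{equation}\label{eq.hyp}
\max_i\mathsf g_{ii}\le K,\qquad \tau\|\mathsf g^{\circ3}\|_\op\le K,
\qquad\text{where }\mathsf g:=(w_i^\top B^{-1}w_j)_{i,j\in F}
\end{equation}
and $K\ge1$. The first says that, for one derivative, the signs act like additional Gaussian noise of covariance $\tau\Gamma_F$.

\begin{lemma}[Block Scores]\label{lem.score}
Assume \eqref{eq.hyp}, and let $\xi_i:=\sqrt{1-t_i}\,\epsilon_i+\sqrt{t_i}\,g_i$ with $t_i\in[0,1]$. Then $V:=Z_B+\sum_{i\in F}\xi_iw_i$ has a score $\rho$ with $\E\rho\rho^\top\preceq c_K(B+\tau\Gamma_F)^{-1}$.
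\end{lemma}

\begin{proof}
Let $\delta_i$ be associated with $\xi_i$ as above. Write $Z_B$ as a sum of four independent copies of $Z_{B/4}$. In Lemma~\ref{lem.shift}, use one copy for the shifts $h_i=\delta_iw_i$ and the other three for their scores. The first identity in \eqref{eq.scalar} becomes
$$
\E\ip{w_i}{\nabla f(V)}=\E\bigl[(\xi_i+\tfrac13(1-t_i)^2R_i)f(V)\bigr],
$$
and $\|(\E R_iR_j)\|_\op\le c_K\|\mathsf g^{\circ3}\|_\op$ by \eqref{eq.schur}. Multiply by $\tau w_i$, sum over $i$, and add the identity $B\,\E\nabla f(V)=\E[Z_Bf(V)]$. With $H:=B+\tau\Gamma_F$, we find that
$$
\rho:=H^{-1}\Bigl(Z_B+\tau\sum_i\xi_iw_i+\frac\tau3\sum_i(1-t_i)^2R_iw_i\Bigr)
$$
is a score. It satisfies
$$
H\,\E[\rho\rho^\top]H\preceq3\bigl(B+\tau^2\Gamma_F+c_K\tau^2\|\mathsf g^{\circ3}\|_\op\Gamma_F\bigr)\preceq c_KH.\qedhere
$$
\end{proof}

Consider a random vector $Z_B+\sum_{i\in D}\epsilon_iw_i$ and a subset $F'\subseteq D$. To \emph{convert a fraction} $s\in[0,1]$ of $F'$ is to replace $B$ by $B+s\Gamma_{F'}$, and $w_i$ by $\sqrt{1-s}\,w_i$ for $i\in F'$. This preserves the total covariance. The \emph{cost} of the conversion is the total variation distance between the old and new laws.

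\begin{lemma}[Conversion Cost]\label{lem.cost}
Let $F'\subseteq F\subseteq D$, and assume \eqref{eq.hyp} for $F$. Converting a fraction $s$ of $F'$ costs at most
$$
c_K\,s\Bigl(\sum_{i,j\in F'}\bigl(w_i^\top Jw_j\bigr)^4\Bigr)^{1/2},
\qquad J:=(B+\tau\Gamma_F)^{-1}.
$$
\end{lemma}

\begin{proof}
The summands outside $F$ are independent of the others and can be omitted. Put $V_t:=Z_B+\sum_{i\in F}\xi_iw_i$, where $t_i=t$ on $F'$ and $t_i=0$ elsewhere. The old and new laws are those of $V_0$ and $V_s$. For a test function with $|f|\le1$, \eqref{eq.scalar} gives
\begin{equation}\label{eq.flow}
\frac d{dt}\E f(V_t)=\frac{1-t}6\sum_{i\in F'}\E D^4f(V_t+\delta_iw_i)[w_i,w_i,w_i,w_i].
\end{equation}
Apply Lemma~\ref{lem.blocks} to $B$ and the vectors $(\varepsilon_0\tau/K)^{1/2}w_i$. It gives a partition $F_1,\ldots,F_5$ of $F$ with
$$
B+\tau\Gamma_{F_a}\succeq\frac{\varepsilon_0}{10K}(B+\tau\Gamma_F).
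$$
Attach an independent copy of $Z_{B/5}$ to each part, so that $V_t$ is a sum of five independent blocks. By Lemma~\ref{lem.score}, each block has a score with second-moment matrix at most $c_KJ$.

For the terms of \eqref{eq.flow} with $i\in F_a$, apply Lemma~\ref{lem.shift}. Use the Gaussian part of block $a$ for the shifts and the scores of the other four blocks for the derivatives. By \eqref{eq.schur}, these terms sum in absolute value to at most
$$
\Bigl(\E\Bigl(\sum_{i\in F'\cap F_a}R_i\Bigr)^2\Bigr)^{1/2}
\le c_K\Bigl(\sum_{i,j\in F'\cap F_a}\mathsf k_{ij}(w_i^\top Jw_j)^4\Bigr)^{1/2}.
$$
Bound the entries of $\mathsf k$, sum over $a$, and integrate over $0<t<s$.
\end{proof}

Taking $\tau=0$ and $s=1$, and using \eqref{eq.fourth}, we obtain a simple special case. If $B\succeq I_d/4$ and $(w_i)_{i\in D}$ has weights with sum at most $\lambda^2\le1$, then
\begin{equation}\label{eq.macro}
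\dTV\Bigl(Z_B+\sum_{i\in D}\epsilon_iw_i,\ Z_{B+\Gamma_D}\Bigr)\le c\lambda.
\end{equation}

\section{Successive halving and the smoothing covariance}\label{sec.halving}

The goal of this section is Proposition~\ref{prop.noise}, which makes a Rademacher sum nearly Gaussian by adding noise of small Hilbert--Schmidt norm. We convert the signs in stages. If $N$ signs remain, the converted ones already supply noise of order one outside a subspace of some dimension $m$. We add noise of variance $m/N$ on this subspace, which is the average squared length of the $N$ projected vectors. We then show that half of the remaining signs can be converted.

In the next two subsections, $m,N>0$ are real numbers, $P$ is an orthogonal projection of rank at most $m$, $P^\perp:=I_d-P$, and
\begin{equation}\label{eq.B0}
B_0\succeq\frac12P^\perp+\frac mNP.
\end{equation}

\subsection{Discarding exceptional vectors}

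\begin{lemma}[Trimming]\label{lem.trim}
Let $(w_i)_{i\in F}$ have weights $(q_i)$, with $\Gamma_F\preceq I_d$ and $\|Pw_i\|^2\le16m/N$. For $0<\sigma\le1$ and $\omega\ge1$, there is $F'\subseteq F$ with $|F\setminus F'|\le N/\omega$ such that the matrix $\mathsf g:=(w_i^\top(B_0+\sigma\Gamma_F)^{-1}w_j)_{i,j\in F'}$ satisfies
\begin{align}
\|\mathsf g^{\circ3}\|_\op&\le c\Bigl(1+\frac{\omega^2m^2}{N^2\sigma^3}\Bigr),\label{eq.trim3}\\
\Bigl(\sum_{i,j\in F'}\mathsf g_{ij}^4\Bigr)^{1/2}&\le c\,\frac{\omega m^{3/2}}{N\sigma^2}+c\Bigl(\sum_{i\in F}q_i^{4/3}\Bigr)^{1/2}.\label{eq.trim4}
\end{align}
\end{lemma}

\begin{proof}
Put $M:=(m/N)P+\sigma P\Gamma_FP$, an invertible operator on the range of $P$. We have $\Gamma_F\succeq\frac12P\Gamma_FP-P^\perp\Gamma_FP^\perp\succeq\frac12P\Gamma_FP-P^\perp$. Hence
$$
B_0+\sigma\Gamma_F\succeq B_0+\tfrac\sigma4\Gamma_F\succeq\tfrac18(M+P^\perp).
$$
Define $\mathsf a_{ij}:=\ip{Pw_i}{M^{-1}Pw_j}$ and $\mathsf b_{ij}:=\ip{w_i}{w_j}$. The matrix $\mathsf a$ has rank at most $m$, operator norm at most $1/\sigma$, and diagonal entries at most $16$. Also $\|\mathsf b\|_\op\le1$. Since $\tr\mathsf a\le m/\sigma$, the set
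$$
F':=\{i\in F:\mathsf a_{ii}\le\omega m/(N\sigma)\}
$$
omits at most $N/\omega$ indices. Restrict all matrices to $F'$. Then $\mathsf g\preceq8(\mathsf a+\mathsf b)$, and
$$
(\mathsf a+\mathsf b)^{\circ3}=\mathsf a^{\circ3}+\mathsf b\circ(3\mathsf a^{\circ2}+3\mathsf a\circ\mathsf b+\mathsf b^{\circ2}).
$$
By \eqref{eq.schur}, the first term has norm at most $(\omega m/(N\sigma))^2/\sigma$, and the second has norm at most $c$. This proves \eqref{eq.trim3}. For \eqref{eq.trim4}, use $\sum\mathsf g_{ij}^4\le c\sum\mathsf a_{ij}^4+c\sum\mathsf b_{ij}^4$. The second sum is controlled by \eqref{eq.fourth}, and
$$
\sum_{i,j}\mathsf a_{ij}^4\le\max_i\mathsf a_{ii}^2\,\|\mathsf a\|_\HS^2\le\Bigl(\frac{\omega m}{N\sigma}\Bigr)^2\frac m{\sigma^2}.\qedhere
$$
\end{proof}

\subsection{Converting half of the signs}

\begin{lemma}[Halving]\label{lem.halving}
There is a universal $m_0\ge4$ for which the following holds. Let $(w_i)_{i\in D}$ have weights with sum at most $\lambda^2$, and suppose that
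$$
|D|\le N,\qquad \Gamma_D\preceq I_d,\qquad m\ge m_0,\qquad N\lambda^2\le m^{8/5}.
$$
Starting from $Z_{B_0}+\sum_{i\in D}\epsilon_iw_i$, a finite sequence of conversions leaves at most $N/2$ nonzero vectors and has total cost at most
$$
c\bigl(m^{-1/20}+m^{3/2}/N+\lambda^{4/3}N^{-1/6}\bigr).
$$
\end{lemma}

\begin{proof}
If $m^{3/2}>N$, convert everything at cost at most one. We may thus assume $m/N\le1/2$. Set aside the indices with $q_i>16\lambda^2/N$ or $\|Pw_i\|^2>16m/N$. There are at most $N/8$ of them, because $\sum_i\|Pw_i\|^2\le m$. On the remaining set $F_0$,
\begin{equation}\label{eq.F0}
w_i^\top B_0^{-1}w_i\le18,\qquad
\Bigl(\sum_{i\in F_0}q_i^{4/3}\Bigr)^{1/2}\le c\,e_0,\qquad e_0:=\lambda^{4/3}N^{-1/6}.
\end{equation}
Conversions shrink the vectors and increase the Gaussian covariance. They therefore preserve \eqref{eq.F0}, the weights, and the hypotheses of Lemma~\ref{lem.trim}. Below, $w_i$ and $\Gamma$ always refer to the current vectors.

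For $\ell\ge0$, define
$$
n_\ell:=m^{(5/4)^\ell},\qquad \omega_\ell:=2^{\ell+4},\qquad
\tau_\ell:=\min\Bigl\{1,\frac{n_\ell^{7/5}}{\omega_\ell^2N}\Bigr\}.
$$
Choose $m_0$ so that $n_\ell^{3/20}\ge\omega_\ell^2$ for all $\ell$. Round $\ell$ starts with an active set $F_\ell$ and a Gaussian covariance $B_\ell$. For $\ell\ge1$, we maintain
\begin{equation}\label{eq.invariant}
n_\ell\le N,\qquad B_\ell\succeq B_0+\frac{n_\ell}N\Gamma_{F_\ell}.
\end{equation}

We first choose $F_\ell'\subseteq F_\ell$ on which \eqref{eq.hyp} holds for $B_\ell$ and $\tau_\ell$, with a universal $K$. The diagonal condition follows from \eqref{eq.F0}. For $\ell=0$, take $F_0'=F_0$. Since $B_0\succeq(m/N)I_d$, \eqref{eq.schur} and \eqref{eq.weights} give
$$
\|\mathsf g^{\circ3}\|_\op\le\Bigl(\frac Nm\Bigr)^3\frac{16\lambda^2}N\le\frac{16N}{m^{7/5}}\le\frac{16}{\tau_0}.
$$
For $\ell\ge1$, apply Lemma~\ref{lem.trim} to $F_\ell$ with $\sigma=n_\ell/N$ and $\omega=\omega_\ell$. Using \eqref{eq.invariant}, \eqref{eq.trim3} and $m\le n_\ell^{4/5}$, we get
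$$
\|\mathsf g^{\circ3}\|_\op\le c\Bigl(1+\frac{\omega_\ell^2m^2N}{n_\ell^3}\Bigr)
\le c\Bigl(1+\frac{\omega_\ell^2N}{n_\ell^{7/5}}\Bigr)\le\frac c{\tau_\ell}.
$$

Suppose that $\tau_\ell<1$. Apply Lemma~\ref{lem.trim} to $F_\ell'$ with $\sigma=\tau_\ell$ and $\omega=\omega_\ell$, and call the resulting set $F_{\ell+1}$. Convert a fraction $s_\ell:=n_{\ell+1}/N$ of $F_{\ell+1}$. The choice of $m_0$ ensures $s_\ell\le\tau_\ell<1$, and \eqref{eq.invariant} holds for $\ell+1$. By Lemma~\ref{lem.cost}, \eqref{eq.trim4} and $B_\ell\succeq B_0$, the cost is at most
$$
cs_\ell\Bigl(\frac{\omega_\ell m^{3/2}}{N\tau_\ell^2}+e_0\Bigr)
=c\,\omega_\ell^5m^{3/2}n_\ell^{5/4-14/5}+cs_\ell e_0
\le c\,\omega_\ell^5n_\ell^{-1/20}+cs_\ell e_0.
$$
The fractions $s_\ell$ at least double from one round to the next, so their sum is at most $2$. The total cost of these rounds is therefore at most $c(m^{-1/20}+e_0)$.

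Eventually $\tau_\ell=1$. In that round, apply Lemma~\ref{lem.trim} to $F_\ell'$ with $\sigma=1$ and $\omega=16$, convert the resulting set with $s=1$, and stop. This costs at most $c(m^{3/2}/N+e_0)$. The number of indices set aside during the whole procedure is at most
$$
\frac N8+2\sum_{\ell\ge0}\frac N{\omega_\ell}+\frac N{16}<\frac N2,
$$
and all other vectors have been reduced to zero.
\end{proof}

\subsection{Summation over the stages}

\begin{proposition}[Smoothing Covariance]\label{prop.noise}
For every $\eta>0$, there are $K<\infty$ and $\lambda_0>0$ with the following property. If $\sum_{i=1}^nv_iv_i^\top=I_d$ and $(v_i)$ has weights with sum at most $\lambda^2\le\lambda_0^2$, then some $A\succ0$ satisfies
$$
\|A\|_\HS\le K\lambda^2,\qquad
\dTV\Bigl(\sum_i\epsilon_iv_i+Z_A,\ Z_{I_d+A}\Bigr)\le\eta.
$$
\end{proposition}

\begin{proof}
Fix $M\ge m_0$, and put $N_k:=2^{k-3}\lambda^{-2}$ for $k\ge0$. Choose $k^*\ge1$ with $N_{k^*}\ge n$. We construct sets
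$$
\{1,\ldots,n\}=D_{k^*}\supseteq\cdots\supseteq D_0,\qquad |D_k|\le N_k.
$$
At stage $k$, the current random vector is $Z_B+\sum_{i\in D_k}\epsilon_ia_iv_i$, where $0\le a_i\le1$, and its total covariance is at least $I_d$. Put $G_k:=\sum_{i\in D_k}v_iv_i^\top$ and $f_k:=\|G_k\|_\HS$. Let $P_k$ be the spectral projection of $G_k$ for the eigenvalues above $1/2$. Its rank is at most $4f_k^2$, and
$$
B\succeq I_d-G_k\succeq\tfrac12P_k^\perp.
$$
For $k\ge1$, define
$$
m_k:=M\max\{f_k^2,2^{5k/8}\},\qquad A_k:=\frac{m_k}{N_k}P_k.
$$
After adding $Z_{A_k}$, we may apply Lemma~\ref{lem.halving} with $m=m_k$ and $N=N_k$. The surviving indices form $D_{k-1}$. At the last stage, \eqref{eq.weights} gives $f_0^3\le N_0\lambda^2=1/8$. Thus $B\succeq I_d/2$, and by \eqref{eq.macro} the remaining signs can be converted at cost $c\lambda$.

To bound the added noise, let $Q_j$ be the sum of the weights over $D_j\setminus D_{j-1}$, where $D_{-1}:=\varnothing$. The triangle inequality and \eqref{eq.weights} give
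$$
\frac{f_k}{N_k^{1/3}}\le\sum_{j=0}^k2^{(j-k)/3}Q_j^{1/3}.
$$
By Young's convolution inequality, $\sum_kf_k^3/N_k\le c\sum_jQ_j\le c\lambda^2$. Also $\sum_k2^{15k/16}/N_k\le c\lambda^2$. Consequently,
$$
\sum_k\|A_k\|_\HS\le\sum_k\frac{m_k^{3/2}}{N_k}\le cM^{3/2}\lambda^2.
$$
Set $A:=\sum_kA_k+\lambda^2d^{-1/2}I_d$. Adding all this noise at the start can only reduce the cost of each conversion. The distance in the statement is therefore at most
$$
c\lambda+c\sum_{k\ge1}\Bigl(m_k^{-1/20}+\frac{m_k^{3/2}}{N_k}+\lambda^{4/3}N_k^{-1/6}\Bigr)
\le c\bigl(M^{-1/20}+M^{3/2}\lambda^2+\lambda\bigr)
$$
when $\lambda\le1$. Choose $M$ large, and then $\lambda_0$ small.
\end{proof}

\section{From total variation to convex sets}\label{sec.convex}

Proposition~\ref{prop.noise} gives only a small constant error, and only after noise is added. In this section we remove the noise and turn that constant into a contraction factor.

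Fix $A\succ0$ and put $\alpha:=\|A\|_\HS^{1/2}$. For a nonempty compact convex set $C$, let
$$
u_C(x):=\operatorname{dist}(A^{-1/2}x,A^{-1/2}C),\qquad
C^-:=\{x:x+2A^{1/2}y\in C\text{ whenever }\|y\|\le1\}.
$$
For $x\notin C$, the metric projection provides a vector $\nu(x)$, depending continuously on $x$, such that
\begin{equation}\label{eq.normal}
\nu(x)^\top A\nu(x)=1,\qquad \ip{x-y}{\nu(x)}\ge u_C(x)\quad(y\in C).
\end{equation}

Nazarov's theorem \cite{Nazarov} states that, for $Q\succ0$, a convex set $C$ and $t>0$,
$$
\Prob\bigl(Z_{Q^{-1}}\notin C,\ \operatorname{dist}(Z_{Q^{-1}},C)\le t\bigr)\le c\,t\|Q\|_\HS^{1/2}.
$$
Letting $t\to0$ bounds the Gaussian surface area of every convex set. The coarea formula, applied to the inner parallel sets, then gives the same estimate for the inner shell of width $t$. Now let $G$ be Gaussian with any mean and with covariance at least $I_d/4$. The inverse covariance of $A^{-1/2}G$ is at most $4A$. Summing over shells of unit width, we obtain
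\begin{equation}\label{eq.shell}
\E\bigl[e^{-u_C(G)^2/8}\one_{\{G\notin C\}}\bigr]\le c\alpha,
\qquad
\Prob(G\in C\setminus C^-)\le c\alpha.
\end{equation}
We also use two standard consequences of Pinsker's inequality. If $\Sigma\succeq I_d/4$, then
\begin{equation}\label{eq.pinsker}
\dTV(Z_\Sigma+x,Z_\Sigma+y)\le\|x-y\|,\qquad
\dTV(Z_\Sigma,Z_{\Sigma'})\le c\|\Sigma-\Sigma'\|_\HS.
\end{equation}

\begin{proposition}[Contraction]\label{prop.contraction}
Let $S_1,S_2,G_1,G_2$ be independent, where $G_a\sim N(0,\Sigma_a)$, $\Sigma_a\succeq I_d/4$, and $\Sigma_1+\Sigma_2=I_d$. Put
$$
\eta:=\dTV(S_2+Z_A,G_2+Z_A),\qquad
\vartheta:=\dTV(S_1+G_2,Z)+\dTV(G_1+S_2,Z).
$$
Then
$$
\dC(S_1+S_2,Z)\le4\eta\,\dC(S_1,G_1)+c(\alpha+\vartheta).
$$
\end{proposition}

\begin{proof}
We may assume $\alpha\le1$. Write $\mu_a,\gamma_a,\gamma$ for the laws of $S_a,G_a,Z$, and put $\Delta:=\dC(S_1+S_2,Z)$ and $\Delta_1:=\dC(S_1,G_1)$. By inner regularity, it suffices to consider a nonempty compact convex set $C$. Let $\zeta,\zeta'$ be independent copies of $Z_A$.

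\emph{Upper bound.} Let $p$ and $p_0$ be the densities of $S_2+\zeta$ and $G_2+\zeta$. Define
$$
a:=\min\{1,p_0/p\},\qquad \chi:=a(S_2+\zeta)\,a(S_2+\zeta').
$$
Then $\E(1-\chi)\le2\eta$. Since $\chi\le a(S_2+\zeta)$, every measurable $\Phi\ge0$ satisfies
\begin{equation}\label{eq.domination}
\E[\chi\,\Phi(S_1,S_2+\zeta,\zeta')]\le\E\,\Phi(S_1,G_2+\zeta,\zeta').
\end{equation}
With $H:=\Sigma_2+2A$, set
$$
Y:=S_2+\zeta+\zeta',\quad
\widetilde Y:=Y-2AH^{-1}Y,\quad
\xi:=\zeta-AH^{-1}Y,\quad
\xi':=\zeta'-AH^{-1}Y.
$$
Thus $\widetilde Y-S_2=\xi+\xi'$. If $S_2$ is replaced by $G_2$, then $\xi'$ is centered Gaussian, has covariance at most $A$, and is independent of $Y$. In that case $\widetilde Y$ has law $\widetilde\gamma:=N(0,\Sigma_2H^{-1}\Sigma_2)$. We have $\Sigma_2-\Sigma_2H^{-1}\Sigma_2=2AH^{-1}\Sigma_2$, so \eqref{eq.pinsker} gives
\begin{equation}\label{eq.tilde}
\dTV(\widetilde\gamma,\gamma_2)\le c\alpha^2.
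\end{equation}

Suppose that $S_1+S_2\in C$ and $x:=S_1+\widetilde Y\notin C$. By \eqref{eq.normal}, at least one of $\ip{\xi}{\nu(x)}$ and $\ip{\xi'}{\nu(x)}$ is at least $u_C(x)/2$. Interchanging $\zeta$ and $\zeta'$ preserves the joint law, fixes $\chi$ and $x$, and swaps $\xi$ with $\xi'$. It is therefore enough to treat $\xi'$, which is a function of $(S_2+\zeta,\zeta')$. Applying \eqref{eq.domination} and the Gaussian tail bound, and then \eqref{eq.tilde} and \eqref{eq.shell}, we obtain
\begin{equation}\label{eq.first}
\E\bigl[\chi\bigl(\one_C(S_1+S_2)-\one_C(S_1+\widetilde Y)\bigr)\bigr]
\le2\int_{C^c}e^{-u_C^2/8}\,d(\mu_1*\widetilde\gamma)\le c(\alpha+\vartheta).
\end{equation}

We need the reverse comparison with $G_1$ in place of $S_1$. By \eqref{eq.domination},
$$
\E[\chi\|Y-\widetilde Y\|]\le2\|AH^{-1/2}\|_\HS\le4\alpha^2.
$$
By \eqref{eq.pinsker}, we can thus replace $G_1+\widetilde Y$ by $G_1+Y$ with error at most $4\alpha^2$. Given $G_1+S_2=x\notin C$, the probability that $G_1+Y\in C$ is at most $e^{-u_C(x)^2/4}$, by \eqref{eq.normal}. Conditioning on $S_2$ and using \eqref{eq.shell} yields
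\begin{equation}\label{eq.second}
\E\bigl[\chi\bigl(\one_C(G_1+\widetilde Y)-\one_C(G_1+S_2)\bigr)\bigr]\le c\alpha.
\end{equation}

Define measures $\pi_0:=\E[\chi\one_{\{S_2\in\cdot\}}]$ and $\pi_1:=\E[\chi\one_{\{\widetilde Y\in\cdot\}}]$. Both have mass at least $1-2\eta$. Moreover, $\pi_0\le\mu_2$, and $\pi_1\le\widetilde\gamma$ by \eqref{eq.domination}. Hence $\varrho:=(\mu_2-\pi_0)-(\widetilde\gamma-\pi_1)$ has total variation norm at most $4\eta$. Now
$$
\mu_1*(\mu_2-\widetilde\gamma)
=\mu_1*(\pi_0-\pi_1)+\gamma_1*(\pi_1-\pi_0)+\gamma_1*(\mu_2-\widetilde\gamma)+(\mu_1-\gamma_1)*\varrho.
$$
Evaluate this identity at $C$. The first three terms are bounded above by \eqref{eq.first}, \eqref{eq.second} and \eqref{eq.tilde}, and the last is at most $4\eta\Delta_1$. Using \eqref{eq.tilde} on the left as well, we conclude that
\begin{equation}\label{eq.upper}
\Prob(S_1+S_2\in C)-\gamma(C)\le4\eta\Delta_1+c(\alpha+\vartheta).
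\end{equation}

\emph{Lower bound.} If $C^-$ is empty, then $\gamma(C)\le c\alpha$ by \eqref{eq.shell}. Otherwise put $u:=u_{C^-}$, so that $u>2$ outside $C$. By \eqref{eq.normal} for $C^-$,
$$
\Prob(S_1+S_2+\zeta\in C^-)\le\Prob(S_1+S_2\in C)+\E\psi(S_1+S_2),
$$
where
$$
\psi:=e^{-u^2/2}\one_{\{u>2\}}=e^{-\max\{u,2\}^2/2}-e^{-2}\one_{\{u\le2\}}.
$$
The two functions on the right take values in $[0,e^{-2}]$ and have convex superlevel sets. Therefore
$\E\psi(S_1+S_2)\le\E\psi(Z)+2e^{-2}\Delta\le c\alpha+\Delta/2$.
On the other hand,
$$
\mu_1*\mu_2-\gamma=(\mu_1-\gamma_1)*(\mu_2-\gamma_2)+(\mu_1-\gamma_1)*\gamma_2+\gamma_1*(\mu_2-\gamma_2).
$$
Convolving with the law of $\zeta$, and using \eqref{eq.pinsker} and \eqref{eq.shell}, we get
$$
\Prob(S_1+S_2+\zeta\in C^-)\ge\Prob(Z+\zeta\in C^-)-2\eta\Delta_1-\vartheta
\ge\gamma(C)-c\alpha-2\eta\Delta_1-\vartheta.
$$
It follows that
$$
\gamma(C)-\Prob(S_1+S_2\in C)\le\Delta/2+2\eta\Delta_1+c(\alpha+\vartheta).
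$$
Combine this with \eqref{eq.upper} and take the supremum over $C$.
\end{proof}

\section{Proof of the main theorem}\label{sec.main}

We first treat Rademacher sums by induction on the number of signs. Two further lemmas then transfer the result to general arrays.

\subsection{Rademacher sums}

\begin{proposition}[Rademacher Sums]\label{prop.rademacher}
There is a universal $C_1$ such that, if $\Gamma:=\sum_{i=1}^nv_iv_i^\top\succeq\sigma I_d$ with $\sigma>0$, and $(v_i)$ has weights with sum at most $\lambda^2$, then
$$
\dC\Bigl(\sum_i\epsilon_iv_i,\ Z_\Gamma\Bigr)\le C_1\sigma^{-3/2}\lambda.
$$
\end{proposition}

\begin{proof}
By Lemma~\ref{lem.weights} and homogeneity, the numbers $\sigma^{-3}q_i$ are weights for $(\Gamma^{-1/2}v_i)$. For each $n$, it is thus enough to consider $\Gamma=I_d$ and $\sigma=1$. Take $K$ and $\lambda_0$ from Proposition~\ref{prop.noise} with $\eta=1/64$, and put $\lambda_1:=\min\{\lambda_0/8,\varepsilon_0^{3/2}\}$. If $\lambda\ge\lambda_1$, the assertion holds as soon as $C_1\ge1/\lambda_1$.

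Suppose that $\lambda<\lambda_1$ and that the proposition holds for fewer than $n$ signs. By \eqref{eq.fourth}, $\|v_i\|^2\le\varepsilon_0$. Lemma~\ref{lem.blocks} with $B=0$ splits the sum into two blocks $S_1,S_2$ with covariances $\Sigma_a\succeq I_d/4$. Both blocks are nonempty, so the induction hypothesis gives $\dC(S_1,G_1)\le8C_1\lambda$.

After multiplication by $\Sigma_2^{-1/2}$, the second block has weights with sum at most $64\lambda^2$. Apply Proposition~\ref{prop.noise} and transform back. Since $\Sigma_2\preceq I_d$, we obtain $A\succ0$ with
$$
\|A\|_\HS\le64K\lambda^2,\qquad \dTV(S_2+Z_A,G_2+Z_A)\le1/64.
$$
By \eqref{eq.macro}, $\vartheta\le c\lambda$. Proposition~\ref{prop.contraction} now gives
$$
\dC(S_1+S_2,Z)\le\tfrac12C_1\lambda+c_1\lambda,
$$
where $c_1$ is universal and does not depend on $C_1$. The choice $C_1:=\max\{1/\lambda_1,2c_1\}$ completes the induction.
\end{proof}

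\subsection{General summands}

\begin{lemma}[Covariance Fluctuations]\label{lem.fluct}
Every finite family $x$ satisfies $\E\bigl\|\sum_i\epsilon_ix_ix_i^\top\bigr\|_\op^{3/2}\le2\Lambda(x)$.
\end{lemma}

\begin{proof}
Expand the fourth power and use H\"older's inequality:
$$
\E\tr\Bigl(\sum_i\epsilon_ix_ix_i^\top\Bigr)^4
\le3\sum_{i,j}\|x_i\|^2\|x_j\|^2\ip{x_i}{x_j}^2
\le3\Bigl(\sum_i\|x_i\|^6\Bigr)^{2/3}\Lambda(x)^{4/3}\le3\Lambda(x)^{8/3}.
$$
Jensen's inequality with exponent $3/8$ gives the claim.
\end{proof}

\begin{lemma}[Smoothed Comparison]\label{lem.smoothed}
Assume $\mathcal L\le1/2$. For $D\subseteq\{1,\ldots,n\}$, let $S_D:=\sum_{i\in D}X_i$, and let $G_D$ be an independent centered Gaussian vector with the same covariance. Then
$$
\dTV(S_D+Z/4,\ G_D+Z/4)\le c\mathcal L.
$$
\end{lemma}

\begin{proof}
Let $f$ be a test function with $|f|\le1$. Put $\phi(x):=\E f(x+Z/4)$ and $W:=\sqrt t\,S_D+\sqrt{1-t}\,G_D$. With $X'$ an independent copy of $X$, Gaussian integration by parts gives
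$$
\frac d{dt}\E\phi(W)=\frac12\sum_{i\in D}\E\Bigl[t^{-1/2}\ip{X_i}{\nabla\phi(W)}-D^2\phi(W)[X_i',X_i']\Bigr].
$$
Expand the $i$th term about $W-\sqrt t\,X_i$, which is independent of $(X_i,X_i')$. The terms of order one and two cancel. With $h_i:=-(1-r)\sqrt t\,X_i$, what remains is
$$
\frac{\sqrt t}2\int_0^1\E\sum_{i\in D}\Bigl((1-r)D^3\phi(W+h_i)[X_i,X_i,X_i]-D^3\phi(W+h_i)[X_i',X_i',X_i]\Bigr)dr.
$$

Condition on $X,X',G_D$, and consider the indices with $\|X_i\|\le1$. Write $Z/4$ as a sum of four independent Gaussian vectors and apply Lemma~\ref{lem.shift}. For $x=X$ or $x=X'$, it gives
$$
\begin{aligned}
\Bigl|\sum_{i\in D:\,\|X_i\|\le1}D^3\phi(W+h_i)[x_i,x_i,X_i]\Bigr|
&\le c\Bigl(\sum_{i,j}\ip{x_i}{x_j}^2|\ip{X_i}{X_j}|\Bigr)^{1/2}\\
&\le c\Lambda(x)^{2/3}\Lambda(X)^{1/3}.
\end{aligned}
$$
The expectation of the right side is at most $c\mathcal L$.

For the other indices, use the uniform bound on $D^3\phi$. Since $\max_i\|X_i\|^3\le\Lambda(X)$, we have $\E\|X_i'\|^2\le1$. These indices therefore contribute at most $c\sum_i\E[\|X_i\|^3\one_{\{\|X_i\|>1\}}]$. Let $E_i$ be the event that $X_i$ is the only summand of norm above one. These events are disjoint, and $\Prob(\max_j\|X_j\|>1)\le\mathcal L\le1/2$. By independence,
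$$
\frac12\sum_i\E\bigl[\|X_i\|^3\one_{\{\|X_i\|>1\}}\bigr]\le\sum_i\E\bigl[\|X_i\|^3\one_{E_i}\bigr]\le\mathcal L.
$$
Integrating over $0<t<1$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.main}]
We may assume $\mathcal L\le1/8$. Lemma~\ref{lem.fluct} and Jensen's inequality give
$$
\E\Bigl\|\sum_i\epsilon_i\Cov(X_i)\Bigr\|_\op^{3/2}\le2\mathcal L\le\tfrac14.
$$
For some choice of signs, the norm is therefore at most $1/2$. These signs divide the indices into sets $D_1,D_2$ whose sums $S_1,S_2$ have covariances at least $I_d/4$. Let $G_1,G_2$ be independent centered Gaussian vectors with the same covariances.

Put $v_i:=(X_i-X_i')/2$ and $X_i^\epsilon:=(X_i+X_i')/2+\epsilon_iv_i$. The array $X^\epsilon$ has the same law as $X$. Averaging over the signs only,
$$
\ip{v_i}{v_j}=\E_\epsilon\bigl[\epsilon_i\epsilon_j\ip{X_i^\epsilon}{X_j^\epsilon}\bigr]\quad(i\ne j),
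\qquad
\|v_i\|^2\le\E_\epsilon\|X_i^\epsilon\|^2.
$$
Thus $|\ip{v_i}{v_j}|\le\E_\epsilon|\ip{X_i^\epsilon}{X_j^\epsilon}|$ for all $i,j$. As $\Lambda$ is an increasing convex function of these absolute values, $\E\Lambda(v)\le\mathcal L$.

The random matrix $\Gamma:=\sum_{i\in D_2}v_iv_i^\top$ has mean $\frac12\Cov(S_2)\succeq I_d/8$. By symmetrization and Lemma~\ref{lem.fluct}, $\E\|\Gamma-\E\Gamma\|_\op^{3/2}\le c\mathcal L$. Hence the event $\mathcal E:=\{\Gamma\succeq I_d/16\}$ has probability at least $1-c\mathcal L$. Define $S_2^*$ by its conditional law given $(X_i,X_i')_{i\in D_2}$:
$$
S_2^*:=\frac12\sum_{i\in D_2}(X_i+X_i')+Z_\Gamma\quad\text{on }\mathcal E,
\qquad
S_2^*:=Z/4\quad\text{off }\mathcal E.
$$
Applying Proposition~\ref{prop.rademacher} conditionally on $\mathcal E$ and these vectors gives
\begin{equation}\label{eq.swap}
\dC(S_2,S_2^*)\le\Prob(\mathcal E^c)+64C_1\E\Lambda(v)\le c\mathcal L.
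\end{equation}
Each of $S_2^*$ and $G_1$ is distributed as $Z/4$ plus an independent vector. Consider the sequence
$$
S_1+S_2,\qquad S_1+S_2^*,\qquad G_1+S_2^*,\qquad G_1+S_2,\qquad G_1+G_2.
$$
The first and third steps have convex distance at most $c\mathcal L$ by \eqref{eq.swap}. The second and fourth have the same bound by Lemma~\ref{lem.smoothed}. Since $G_1+G_2\sim N(0,I_d)$, the theorem follows.
\end{proof}

\subsection{The corollaries}

For $3\le p\le6$, we have $(\sum_i\|X_i\|^6)^{1/2}\le(\sum_i\|X_i\|^p)^{3/p}$. Separating the diagonal and using Jensen's inequality,
\begin{equation}\label{eq.split}
\mathcal L\le\Bigl(\sum_{i\ne j}\E|\ip{X_i}{X_j}|^3\Bigr)^{1/2}+\beta_p^{3/p}.
\end{equation}

\begin{proof}[Proof of Corollary~\ref{cor.radial}]
Put $T:=\sum_i\E[\|X_i\|X_iX_i^\top]$. Since $|\ip xy|^3\le\|x\|\|y\|\ip xy^2$, the first term in \eqref{eq.split} is at most $\|T\|_\HS$. For a unit vector $e$, we have $\sum_i\E\ip{X_i}e^2=1$. Jensen's inequality therefore gives
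$$
(e^\top Te)^{p-2}\le\sum_i\E\bigl[\|X_i\|^{p-2}\ip{X_i}e^2\bigr].
$$
Summing over an eigenbasis of $T$ yields $\tr T^{p-2}\le\beta_p$. As $p-2\le2$, it follows that $\|T\|_\HS\le\beta_p^{1/(p-2)}$. If $\beta_p\le1$, the second term in \eqref{eq.split} has the same bound, because $3/p\ge1/(p-2)$. If $\beta_p>1$, use $\Delta_{n,d}\le1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor.iid}]
The first inequality follows from \eqref{eq.split}. Minkowski's inequality gives $(\E\|Y_1\|^p)^{1/p}\le\kappa_p\sqrt d$. Conditioning on $Y_2$ gives
$$
\E|\ip{Y_1}{Y_2}|^3\le\kappa_p^3\,\E\|Y_2\|^3\le\kappa_p^6d^{3/2}.
$$
This proves the second inequality. For $p=6$, its last term is $(d^{3/4}/\sqrt n)^2$, and we may assume $d^{3/4}/\sqrt n\le1$.
\end{proof}

\appendix
\section{Lower bounds}\label{app.lower}

This appendix proves the two parts of Theorem~\ref{thm.lower}.

\subsection{Wishart matrices}

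Let $m\ge2$ be the largest integer with $m(m+1)/2\le d$. On the space of symmetric $m\times m$ matrices with the Hilbert--Schmidt inner product, take
$$
Y_1:=(gg^\top-I_m)/\sqrt2,\qquad g\sim N(0,I_m).
$$
This law is isotropic. Complete it with independent standard Gaussian coordinates to reach dimension $d$. Every marginal is a Gaussian polynomial of degree at most two, so hypercontractivity gives $\kappa_p\le p$. The extra coordinates play no further role. For $n\ge3d^{3/2}$,
$$
c\,d^{3/4}/\sqrt n\le\varepsilon:=m^{3/2}/\sqrt n\le1.
$$
Here $S=(GG^\top-nI_m)/\sqrt{2n}$, where $G$ is an $m\times n$ standard Gaussian matrix, and $Z$ is a standard Gaussian element of the space of symmetric matrices.

Consider the convex function $F(x):=\tr(I_m+x/\sqrt m)^4$. Direct computation gives
$$
\E\tr Y_1^3=2^{-3/2}(m^3+3m^2+4m),\qquad
\E\tr Z^4=\tfrac14(2m^3+5m^2+5m)\le3m^3.
$$
Also $\E\tr S^3=n^{-1/2}\E\tr Y_1^3$ and $\E\tr S^4=n^{-1}\E\tr Y_1^4+(1-n^{-1})\E\tr Z^4$. The first two moments of $S$ and $Z$ agree. Since $m/n\le\varepsilon/m^2\le\varepsilon/4$,
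\begin{equation}\label{eq.gap}
\E F(S)-\E F(Z)\ge\sqrt2\,\varepsilon-3m/n\ge\varepsilon/2.
\end{equation}

We next couple $S$ and $Z$. Integration by parts in $G$ shows that, for symmetric $H$ and test functions $f$,
$$
\E[\ip SHf(S)]=\E\ip{\mathcal T(S)H}{\nabla f(S)},\qquad
\mathcal T(S)H:=H+\frac{SH+HS}{\sqrt{2n}}.
$$
For a centered law with such a Stein kernel, the quadratic Wasserstein distance to the standard Gaussian law is at most $(\E\|\mathcal T-\mathrm{Id}\|_\HS^2)^{1/2}$ \cite[Proposition~3.1]{LNP}. There is thus a coupling with
$$
\E\|S-Z\|_\HS^2\le\frac{2m}n\,\E\|S\|_\HS^2\le2\varepsilon^2.
$$
The mean value theorem gives
$$
|F(S)-F(Z)|\le4\Theta\|S-Z\|_\HS,\qquad
\Theta:=\Bigl(1+\frac{\|S\|_\op+\|Z\|_\op}{\sqrt m}\Bigr)^3.
$$
Since $n\ge m$, the standard tail bounds for extreme singular values of Gaussian matrices \cite{DS} imply $\E\Theta^4\le c$. The Gaussian Poincar\'e inequality likewise gives $\operatorname{Var}F(Z)\le c$.

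Put $U:=F(S)-\E F(Z)$ and $V:=F(Z)-\E F(Z)$. Then $\E|U|+\E|V|\le c$, so $\mathcal E:=\{\max(|U|,|V|)>T\}$ has probability at most $c/T$. Let $\Psi(y):=\max\{-T,\min\{y,T\}\}$. The function $y-\Psi(y)$ is $1$-Lipschitz and vanishes on $[-T,T]$. By \eqref{eq.gap} and H\"older's inequality,
$$
\E\Psi(U)-\E\Psi(V)\ge\frac\varepsilon2-\E\bigl[|U-V|\one_{\mathcal E}\bigr]\ge\frac\varepsilon2-c\,\varepsilon T^{-1/4}.
$$
For a large universal $T$, the right side is at least $\varepsilon/4$. The left side is at most $2T\Delta_{n,d}$, because the sublevel sets of $F$ are convex. This proves part (i).

\subsection{Rare long summands}

By Carath\'eodory's theorem, there is a random vector $\sigma$ in $\{-1,1\}^d$ that takes at most $(d+1)^6$ values and has the same moments up to degree six as the uniform law. It is isotropic, and $\E\ip\sigma\theta^6\le15$ for unit vectors $\theta$. Put $r^2:=64\log(d+1)$. The hypothesis on $n$ says that $r^2n^{1-2/p}\le d$; in particular, $d\ge100$. Take $g\sim N(0,I_d)$ and a Bernoulli variable $b$ with mean $1/n$, with $g,b,\sigma$ independent. Define
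$$
Y_1:=\sqrt{1-r^2/d}\;g+r\sqrt{n/d}\;b\,\sigma.
$$
This law is isotropic, and
$$
\kappa_p\le15^{1/6}\bigl(1+r\,d^{-1/2}n^{1/2-1/p}\bigr)\le4.
$$
Let $C$ be the set of $x$ such that $\ip xs\le r\sqrt d/2$ for every value $s$ of $\sigma$. A union bound gives
$$
\Prob(Z\notin C)\le(d+1)^6e^{-r^2/8}=(d+1)^{-2}.
$$
With probability at least $1/e$, exactly one of the $n$ Bernoulli variables equals one. Given this event and the corresponding value $s$, the variable $\ip Ss/\sqrt d$ is Gaussian with mean $r$ and variance at most one. Therefore
$$
\Delta_{n,d}\ge e^{-1}\bigl(1-e^{-r^2/8}\bigr)-(d+1)^{-2}\ge\tfrac13,
$$
which proves part (ii).

\end{document}
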